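\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,algorithm,algpseudocode,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\wt}{wt}

\title{Rounding Interlacing Families in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random sum of rank one positive semidefinite matrices, drawn from a product distribution or a homogeneous strongly Rayleigh distribution, has an outcome whose norm is at most the largest root of the expected characteristic polynomial. We give a randomized algorithm that finds such an outcome, up to a factor $1+\eps$, in time $m^{O(1)}2^{\tilde O(1/\eps^2)}$, where $m$ is the number of matrices. This improves the $2^{\tilde O(m^{1/3})}$ time algorithm of Anari, Oveis Gharan, Saberi and Srivastava. Recent polynomial time algorithms for the Kadison--Singer problem and for graph signings attain worst-case bounds for those particular problems. Ours approaches the largest root of every instance, so any bound on that root becomes an algorithm.

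The algorithm never estimates a largest root. It uses only the top $\tilde O(\sqrt{\log m}/\eps)$ coefficients of the polynomials it meets, which in general do not determine the largest root within any constant factor. A Markov chain supplies this information with enough accuracy.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $v_1,\dots,v_m\in\C^n$, and let $\mu$ be a strongly Rayleigh distribution on the $r$-element subsets of $[m]$. For example, $\mu$ may pick one element independently from each block of a partition, or pick a uniform spanning tree of a graph. Let $\lambda^*$ be the largest root of
\[ \E_{S\sim\mu}\det\Big(zI-\sum_{i\in S}v_iv_i^*\Big). \]
This polynomial is real-rooted, and some $S$ in the support of $\mu$ has $\norm{\sum_{i\in S}v_iv_i^*}\le\lambda^*$. This was proved with interlacing families by Marcus, Spielman and Srivastava \cite{MSS2} for independent choices, and by Anari and Oveis Gharan \cite{AO} in general.

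\begin{problem}\label{prob}
For fixed $\eps>0$, can one find in polynomial time a set $S$ in the support of $\mu$ with $\norm{\sum_{i\in S}v_iv_i^*}\le(1+\eps)\lambda^*$?
\end{problem}

The existence proof decides the elements one by one, each time passing to a conditional distribution whose largest root is no larger. A direct simulation needs $m$ comparisons of largest roots, each with relative error about $\eps/m$. Anari, Oveis Gharan, Saberi and Srivastava \cite{AOSS} showed that such accuracy generally requires polynomially many coefficients. By deciding many elements at once they obtained the running time $2^{\tilde O(m^{1/3})}$. They suggested that a faster algorithm might follow some better conditioned quantity than the largest root.

We carry out this suggestion. The quantities we follow are two ratios of interlacing polynomials for each element, evaluated slightly to the right of all the roots. We obtain the following results.

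\paragraph{A Polynomial Time Rounding Algorithm.}
Theorem \ref{thm:main} answers Problem \ref{prob} affirmatively, with a randomized algorithm whose running time is
\[ m^{O(1)}\cdot 2^{O(\eps^{-2}\log^3(2/\eps))}. \]
The exponent of $m$ does not depend on $\eps$, and the time remains polynomial down to $\eps=(\log m)^{-1/2+o(1)}$. The distribution is given by an oracle for its generating polynomial, as in \cite{AOSS}. There is no assumption on the vectors, and the determinant may be replaced by any hyperbolic polynomial.

\paragraph{Rounding from Few Coefficients.}
The top $K\le\log n$ coefficients of a real-rooted polynomial of degree $n$ determine its largest root only up to a factor $n^{\Omega(1/K)}$, and in the worst case approximate knowledge of further coefficients is of little help \cite{AOSS}. This was taken there as evidence against a generic approach by Markov chains. Our algorithm uses only $K=\tilde O(\sqrt{\log m}/\eps)$ coefficients, and Theorem \ref{thm:oracle} extracts what it needs from a Markov chain. The lower bounds do not apply because we never locate the largest root. Instead we prove that it stays away from a barrier under our control.

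\paragraph{Approximating the Largest Root.}
The same chain, combined with the Chebyshev test of \cite{AOSS}, approximates $\lambda^*$ itself within a factor $1+\eps$ in time $m^{O(1/\sqrt\eps)}$ (Theorem \ref{thm:root}).

\subsection{Motivation and Applications}

A proof by interlacing families consists of a bound on $\lambda^*$, which depends on the problem, and the passage from $\lambda^*$ to an outcome, which does not. Theorem \ref{thm:main} makes the second part algorithmic. Section \ref{sec:apps} applies it to Kadison--Singer partitions, strongly Rayleigh distributions, $2$-lifts and hyperbolic polynomials.

\paragraph{Earlier Algorithms}
To our knowledge, \cite{AOSS} has the best published running time for Problem \ref{prob}. Its method was extended to hyperbolic polynomials in \cite{ZZ}. Cohen \cite{Coh} obtained polynomial time for a family of Ramanujan graphs whose polynomials can be computed exactly.

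Several consequences of the method have recently been made algorithmic by other means. Ezeunala and Jiang \cite{EJ}, Kathuria \cite{Kat2}, and Song and Yue \cite{SY} solved Weaver's form of the Kadison--Singer problem in polynomial time; see also \cite{JSS,Ban}. Thin trees are constructed in \cite{Kat3,OAI}. Jadbabaie, Saberi and Sra \cite{JSS} find signings of norm below $2\sqrt{\Delta-1}$ for bipartite graphs of maximum degree $\Delta$, and Xu \cite{Xu} does so deterministically. These guarantees are expressed through parameters such as the variance or the maximum degree, rather than through the root $\lambda^*$ of the given instance.

\paragraph{Techniques}
Fix a barrier $x>\lambda^*$. The expected characteristic polynomial is the sum of two parts, according to whether a given element is in $S$. It is natural to choose a part with probability proportional to its value at $x$. We modify this rule by raising the barrier by $\delta\approx\eps$ in the coordinate of each element that is included. The resulting slack absorbs errors of order $\delta$ in the probabilities. These errors do not accumulate, because each element is charged in its own coordinate.

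The slack also keeps the roots away from $x$, provided that the two ratios of the element being decided vary slowly near $x$. When no element has this property we increase $x$. Each increase shrinks a barrier function, and this limits the total increase to $\delta$. The roots then stay at distance roughly $\eps^2/\log m$ from $x$, and at that distance few coefficients are enough to evaluate the ratios.

Several ingredients come from earlier work. Barrier functions and their monotonicity are from \cite{BSS,MSS2}, and our multivariate polynomial is a form of those in \cite{AO,LR}. Ratios of determinants serve as transition probabilities in \cite{JSS}. A reserve that is released when a coordinate is fixed appears in \cite{EJ,Kat2,JSS,Ban}. Extrapolation from top coefficients follows \cite{AOSS} and Barvinok \cite{Bar}. That Markov chains can approximate the top coefficients of mixed characteristic polynomials is remarked in \cite{AOSS}. The main new ingredients are Lemma \ref{lem:step} and its use to maintain the distance from the roots.

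\paragraph{Discussion}
We do not know whether the algorithm can be derandomized, or whether its running time can be made polynomial in $1/\eps$. The error is relative to the whole norm. Hence, for Weaver's problem with squared lengths at most $\alpha$, we get discrepancy $O(\sqrt\alpha)$ in polynomial time only when $\alpha\ge(\log m)^{-1+o(1)}$, while the algorithms cited above work for all $\alpha$. Our setting contains both families for which \cite{AOSS} constructs oracles. We do not treat families built from random permutations, such as the one in \cite{Coh}.

\section{Preliminaries}

We write $\bx^T=\prod_{i\in T}x_i$, $\partial_i=\partial/\partial x_i$ and $\partial^T=\prod_{i\in T}\partial_i$. The indicator vector of $T$ is $\one_T$, the all-ones vector is $\one$, and $T+i$ means $T\cup\{i\}$. The coefficient of $u^d$ in a power series $F$ is $[u^d]F$. Logarithms written $\log$ are binary, and $m\ge2$. Facts \ref{fact:pick}, \ref{fact:submod} and \ref{fact:structure} are proved in Appendix \ref{app}.

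\paragraph{Stable Polynomials}
A real polynomial is \emph{stable} if it does not vanish when all its variables lie in the open upper half-plane.

\begin{fact}[\cite{LS,Wag}]\label{fact:closure}
Each of the following operations takes stable polynomials to a stable polynomial or to zero: products, positive rescaling of a variable, setting a variable to a real number, limits of bounded degree, the operators $\sum_{i\in T}\partial_i$, and, for multiaffine polynomials, the operators $1-\partial_i\partial_j$.
\end{fact}

\begin{fact}\label{fact:pick}
Suppose that $A(\bx)+wB(\bx)$ is stable in $(\bx,w)$ and $B\ne0$. Then $\partial_j(A/B)\ge0$ for all $j$ at every real point where $B$ does not vanish. Moreover, for every $\by\in\R^m$,
\[ (A/B)(\by+z\one)=c_0+cz-\sum_\nu\frac{w_\nu}{z-s_\nu}, \]
where $c_0\in\R$, $c\ge 0$, $w_\nu\ge0$, and the $s_\nu$ are roots of $B(\by+z\one)$.
\end{fact}

A multiaffine polynomial $h(\by)=\sum_Th_T\by^T$ is \emph{admissible} if it is stable, its coefficients are nonnegative, and $h_\emptyset=1$.

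\begin{fact}\label{fact:submod}
If $h$ is admissible, then $\{T:h_T>0\}$ is closed under taking subsets, and $h_{T+i+j}h_T\le h_{T+i}h_{T+j}$ for distinct $i,j\notin T$.
\end{fact}

A distribution $\mu$ on subsets of $[m]$ is \emph{strongly Rayleigh} \cite{BBL} if $g_\mu(\bx)=\sum_S\mu(S)\bx^S$ is stable. This property survives conditioning on $i\in S$ or on $i\notin S$. The polynomial $g_\mu(\one+\by)=\sum_T\Pr[T\subseteq S]\by^T$ is then admissible. We put $p_i=\Pr[i\in S]$.

\paragraph{Instances}
\begin{definition}
An \emph{instance} is a pair $(\mu,h)$, where $\mu$ is a strongly Rayleigh distribution on $r$-element subsets of $[m]$, $r\geq 1$, and $h$ is admissible. Put
\[ \chi_S(\bx)=\sum_{T\subseteq S}(-1)^{|T|}h_T\,\bx^{S\setminus T},\qquad P_\mu(\bx)=\E_{S\sim\mu}\chi_S(\bx). \]
Let $\lambda(S)$ be the largest root of $\chi_S(z\one)$, and $\lambda^*=\lambda^*(\mu,h)$ the largest root of $P_\mu(z\one)$.
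\end{definition}

The polynomial $P_\mu$ is stable, since it is nonzero and equals $\prod_i(1-\partial_{x_i}\partial_{y_i})\,g_\mu(\bx)h(\by)$ at $\by=0$. The coefficients of $P_\mu(z\one)$ alternate in sign, so its roots are nonnegative. Their sum is $\sum_ip_ih_{\{i\}}$. Replacing $h(\by)$ by $h(\by/\theta)$ divides $\lambda^*$ and every $\lambda(S)$ by $\theta$.

The main example is $h(\by)=\det(I+\sum_iy_iv_iv_i^*)$, whose coefficients are the Gram determinants of the vectors. Here $\chi_S(z\one)=z^{r-n}\det(zI-\sum_{i\in S}v_iv_i^*)$. So $\lambda(S)=\norm{\sum_{i\in S}v_iv_i^*}$, and $\lambda^*$ is as in Problem \ref{prob}.

An instance is given by oracles that evaluate $g_\mu$ and $h$. Running times count oracle calls, arithmetic operations and biased coin flips. Univariate interpolation gives any $h_T$, any polynomial $\chi_S(z\one)$, and any probability $\Pr[T\subseteq S,\ J\cap S=\emptyset]$ in polynomial time. In particular we can work with conditionings of $\mu$.

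\paragraph{Stieltjes Functions}
A \emph{Stieltjes function} is a finite sum
\[ g(z)=g_\infty+\sum_\nu\frac{w_\nu}{z-s_\nu},\qquad g_\infty,w_\nu\ge0,\quad s_\nu\in\R. \]
Its \emph{mass} is $\sum_\nu w_\nu$. Its \emph{moments} are the coefficients in the expansion $g(z)=\sum_{d\ge0}M_d\,z^{-d}$ at infinity, so $M_0=g_\infty$ and $M_{d+1}=\sum_\nu w_\nu s_\nu^d$. The moments $M_0,\dots,M_K$ depend only on the top $K+1$ coefficients of the numerator and denominator of $g$. When a point $x$ to the right of the poles is understood, we write
\[ g[d]=[u^d]\,g(x-u). \]
Thus $g[0]=g(x)$, and $g[d]=\sum_\nu w_\nu(x-s_\nu)^{-d-1}\ge0$ for $d\ge1$.

\paragraph{Partial Roundings}
Fix $0<\delta\le1/10$. Let $(\mu,h)$ be an instance, and let $I$ be contained in every set in the support of $\mu$. We think of $I$ as the set of elements already included, and put $\rho=r-|I|$. For $i\notin I$ with $p_i>0$, define polynomials $B_i,D_i,O_i$ that do not involve $x_i$ by
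\[ \sum_{S\ni i}\mu(S)\chi_S=x_iB_i-D_i,\qquad \sum_{S\not\ni i}\mu(S)\chi_S=O_i. \]
Note that $B_i=\partial_iP_\mu$. Restricting to the line $\bx=z\one+\delta\one_I$, we obtain the univariate functions
\[ P=P_\mu,\qquad b_i=\frac{B_i}{P_\mu},\qquad \kappa_i=\frac{D_i}{B_i},\qquad W=\sum_{i\notin I}b_i. \]
Elements with $p_i=0$ are omitted from such sums.

\begin{fact}\label{fact:structure}
The following hold.
\begin{enumerate}[(a)]
\item $P$ is monic with real roots $\alpha_1\ge\dots\ge\alpha_r\ge-\delta$, and $\lambda^*(\mu,h)\le\alpha_1+\delta$.
\item The polynomials $O_i+wB_i$ and $-D_i+wB_i$ are stable. On the line, $B_i$ interlaces $P$. Both $b_i$ and $\kappa_i$ are Stieltjes functions with poles in $[-\delta,\alpha_1]$. At infinity they equal $0$ and $h_{\{i\}}$ respectively, and $b_i$ has mass $p_i$.
\item There are $\omega_j\in[0,1]$ with $\sum_j\omega_j=\rho$ such that
\[ W(z)=\sum_j\frac{\omega_j}{z-\alpha_j},\qquad \sum_{i\notin I}b_i(z)\kappa_i(z)=\sum_j\frac{\omega_j\alpha_j}{z-\alpha_j}. \]
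\item Let $I_0\subseteq I$ and $\rho_0=r-|I_0|$. The roots $\beta_1\ge\dots\ge\beta_{r-\rho_0}$ of $\chi_{I_0}((z+\delta)\one)$ satisfy $\alpha_j\ge\beta_j\ge\alpha_{j+\rho_0}$.
\end{enumerate}
\end{fact}

\paragraph{Chebyshev Polynomials and Supermartingales}
The Chebyshev polynomial $T_K$ has all its roots in $[-1,1]$ and is bounded by $1$ in absolute value there. Its coefficients are at most $3^K$ in absolute value, and $T_K(1+y)\ge\frac12(1+\sqrt{2y})^K$ for $y\ge0$; see \cite{AOSS} for the last bound. We also use the maximal inequality: a nonnegative supermartingale started at $Z_0$ ever reaches the value $c$ with probability at most $Z_0/c$.

\section{Rounding in Polynomial Time}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that receives an instance $(\mu,h)$ and $0<\eps\le1$, and with probability at least $9/10$ outputs a set $S$ in the support of $\mu$ such that
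\[ \lambda(S)\le(1+\eps)\,\lambda^*(\mu,h). \]
It runs in time $m^{O(1)}\,2^{O(\eps^{-2}\log^3(2/\eps))}$.
\end{theorem}

The algorithm bases its decisions on the first few moments of $b_i$ and $\kappa_i$. Computing $K$ moments by enumeration takes time $m^{O(K)}$. The next theorem replaces the base $m$ by a constant.

\begin{theorem}\label{thm:oracle}
Suppose that $\alpha_1\le2$, $i\notin I$, $p_i>0$ and $0<\eta<1$. A randomized algorithm estimates the moments $M_0,\dots,M_K$ of $b_i$ with additive error $\eta$ in time $2^{O(K)}(m/\eta)^{O(1)}$, and those of $\kappa_i$ in time $2^{O(K)}(m/(\eta p_i))^{O(1)}$. The failure probability can be made $\varphi\le 1/2$ at the cost of a factor $O(\log(1/\varphi))$.
\end{theorem}

With more moments one can also find the largest root, although the rounding algorithm has no need for it.

\begin{theorem}\label{thm:root}
For $0<\eps\le1$, a randomized algorithm approximates $\lambda^*(\mu,h)$ within a factor $1+\eps$, with probability at least $9/10$, in time $m^{O(1/\sqrt\eps)}$.
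\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}: The Rounding Algorithm}

Put $\delta=\eps/10$. We first assume that $\lambda^*\le1$ and find a set with $\lambda(S)<1+3\delta$. The parameters are
\[ k=\lceil10\log(m/\delta)\rceil,\qquad \ell=\lceil\log(3200k/\delta)\rceil,\qquad q=20\ell,\qquad \gamma=\frac{\delta^2}{10^4qk}. \]
They satisfy $\ell\ge20$ and $1/\gamma\le\ell(3200k/\delta)^2\le8^\ell$.

A \emph{state} is a triple $(\mu,I,x)$ with $\mu$ and $I$ as in the preliminaries and $x>\alpha_1$. To \emph{include} $i$ is to condition $\mu$ on $i\in S$ and add $i$ to $I$. To \emph{exclude} $i$ is to condition $\mu$ on $i\notin S$. We measure the variation of a Stieltjes function near $x$ by
\[ R(g)=8q\gamma\,g[1]+k(2\gamma)^\ell g[\ell], \]
and define the \emph{roughness} of the element $i$ to be $R(b_i)/b_i(x)+R(\kappa_i)$. The analysis uses the potentials
\[ V_{N,t}=\sum_{j=1}^r\Big(\frac{t}{x-\alpha_j}\Big)^N, \]
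which the algorithm does not compute. The key lemma says that an element of small roughness can be decided safely using an imprecise probability. We prove it in Section \ref{sec:step}.

\begin{lemma}\label{lem:step}
Consider a state with $x\le2$, and an element $i\notin I$ with $p_i>0$ and roughness at most $\delta/16$. Suppose that
\begin{equation}\label{eq:pi}
\big|\hat\pi-b_i(x)\,(x-\kappa_i(x)+\delta/2)\big|\le\delta\, b_i(x)/4 .
\end{equation}
Include $i$ with probability $\min\{1,\max\{0,\hat\pi\}\}$, and exclude it otherwise. Then every outcome of positive probability is a state. Moreover, none of the quantities
\[ W(x),\qquad V_{k,\gamma}+2k\rho,\qquad V_{q,8\gamma}+2q\rho \]
increases in expectation.
\end{lemma}

The potential $V_{k,\gamma}$ will keep all roots at distance $\gamma/2$ from $x$. The potential $V_{q,8\gamma}$ will show that very few of them come within distance $4\gamma$. The next claim turns the first of these properties into estimates. Put $\xi=\delta/(10^4(8q+k2^\ell))$.

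\begin{claim}\label{claim:estimate}
There is $K=O(\ell/\sqrt\gamma)$ with the following property. Suppose that $1\le x\le2$, $x-\alpha_1\ge\gamma/2$ and $p_i\ge\gamma/(24m)$. From the moments $M_0,\dots,M_K$ of $b_i$ and $\kappa_i$, given with a suitable error $\eta=2^{-O(K)}/m$, one can compute in time $K^{O(1)}$ nonnegative numbers with
\begin{equation}\label{eq:est}
|\hat b_i[d]-b_i[d]|\le\xi\gamma^{-d}b_i(x),\qquad |\hat\kappa_i[d]-\kappa_i[d]|\le\xi\gamma^{-d}(1+\kappa_i(x))\qquad(0\le d\le\ell).
\end{equation}
\end{claim}

\begin{proof}
Let $g$ be $b_i$ or $\kappa_i$. Its poles lie in $[-1,x-\gamma/2]$, so its mass is at most $3g(x)$. Let $T$ be $T_K$ composed with the increasing affine map from this interval onto $[-1,1]$. Since $T$ is real-rooted, on the disc $|z-x|\le\gamma/4$ we have
\[ |T(z)|\ge T(\mathrm{Re}\,z)\ge T_K(1+\gamma/6)\ge\max\{1,\tfrac12e^{K\sqrt\gamma/4}\}. \]
The expression $(1-T(s)/T(z))/(z-s)$ is a polynomial in $s$ of degree $K-1$, and its coefficients are $2^{O(K)}$ on the disc. Therefore
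\[ \tilde g(z)=g_\infty+\sum_\nu w_\nu\frac{1-T(s_\nu)/T(z)}{z-s_\nu} \]
is an explicit linear combination of $M_0,\dots,M_K$ with coefficients of that size. On the disc, $|g-\tilde g|\le24\,g(x)\gamma^{-1}e^{-K\sqrt\gamma/4}$. Substitute the approximate moments in $\tilde g$ and expand at $x$. By Cauchy's estimate this gives $g[d]$ with error at most
\[ (4/\gamma)^d\big(24\,g(x)\gamma^{-1}e^{-K\sqrt\gamma/4}+2^{O(K)}\eta\big). \]
Now $\log(4^\ell/(\gamma\xi))=O(\ell)$ and $b_i(x)\ge p_i/3\ge\gamma/(72m)$. So $K$ and $\eta$ can be chosen as stated. Replacing a negative estimate by zero only reduces its error.
\end{proof}

The procedure is given in Algorithm \ref{alg}. In it, $\mu$ and $p_i$ always refer to the current conditional distribution. The estimated roughness is obtained by substituting the estimates into the definition of roughness.

\begin{algorithm}
\caption{Rounding an instance with $\lambda^*\le1$}\label{alg}
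\begin{algorithmic}[1]
\State $I\gets\emptyset$, \ $x\gets1+\delta$, \ $\rho_0\gets r$. \Comment{the first phase begins}
\While{$|I|<r$}
 \If{$r-|I|\le\rho_0/2$}
  \State $\rho_0\gets r-|I|$, \ $x\gets x+8\gamma$. \Comment{a new phase begins}
 \EndIf
 \State If $x>1+2\delta$, stop and report failure.\label{line:check}
 \State For all $i\notin I$ with $p_i\ge\gamma/(24m)$, compute $\hat b_i,\hat\kappa_i$ by Theorem \ref{thm:oracle} and Claim \ref{claim:estimate}.
 \If{some such $i$ has $\hat\kappa_i[0]\le9$ and estimated roughness at most $\delta/32$}\label{line:test}
  \State $\hat\pi\gets\hat b_i[0]\,(x-\hat\kappa_i[0]+\delta/2)$.
  \State Include $i$ with probability $\min\{1,\max\{0,\hat\pi\}\}$, and exclude it otherwise.
 \Else
  \State $x\gets x+\gamma$.\label{line:push}
 \EndIf
\EndWhile
\State \Return $I$.
\end{algorithmic}
\end{algorithm}

At line \ref{line:check} we always have $\rho\ge1$ and $\rho>\rho_0/2$. Call the state at that line \emph{regular} if
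\begin{enumerate}[(i)]
\item $x\le1+2\delta$,
\item $x-\alpha_1\ge\gamma/2$, and
\item at most $\rho_02^{-q/2}$ roots of $P$ lie within distance $4\gamma$ of $x$.
\end{enumerate}
Whenever $x\le2$, Fact \ref{fact:structure} gives $W(x)\ge\rho/3$. The next claim shows that from a regular state we either decide an element safely or shrink $W$.

\begin{claim}\label{claim:progress}
Suppose that the state is regular and the estimates satisfy \eqref{eq:est}. If an element passes the test on line \ref{line:test}, then Lemma \ref{lem:step} applies to it. If none passes, then
\[ W(x+\gamma)\le\Big(1-\frac{\delta}{40000q}\Big)W(x). \]
\end{claim}

\begin{proof}
By \eqref{eq:est}, $\kappa_i(x)\le8$ implies $\hat\kappa_i[0]\le9$, which in turn implies $\kappa_i(x)\le10$. When $\kappa_i(x)\le10$, the choice of $\xi$ shows that the true roughness $y$ and its estimate $\hat y$ satisfy
\[ (1-\xi)\hat y\le y+12\cdot10^{-4}\delta,\qquad y\le(1+\xi)\hat y+12\cdot10^{-4}\delta. \]
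So an element that passes has roughness at most $\delta/16$. For this element the left side of \eqref{eq:pi} is at most $20\xi b_i(x)$. This proves the first assertion. We also see that $i$ passes whenever
\begin{equation}\label{eq:good}
\text{its roughness is at most }\delta/64,\qquad\kappa_i(x)\le8,\qquad p_i\ge\gamma/(24m).
\end{equation}

Suppose that $R(W)\le\delta W(x)/800$, and draw $i\notin I$ with probability $b_i(x)/W(x)$. Since $\alpha_j\le2$, Fact \ref{fact:structure}(c) gives, for every $d\ge0$,
\[ \sum_{i\notin I}b_i(x)\,\kappa_i[d]\le\sum_{i\notin I}[u^d]\big(b_i(x-u)\kappa_i(x-u)\big)\le2W[d]. \]
Hence the expected roughness is at most $3\delta/800$, and $\E\kappa_i(x)\le2$. By Markov's inequality, each of the first two conditions in \eqref{eq:good} fails with probability at most $1/4$. So does the third, because $b_i(x)\le2p_i/\gamma$ and $W(x)\ge1/3$. Thus some element passes.

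If none passes, it follows that $R(W)>\delta W(x)/800$. Split the roots according to whether they are within $4\gamma$ of $x$, and use (ii), (iii) and $W(x)\ge\rho_0/6$. The second term of $R(W)$ is
\[ k\sum_j\frac{\omega_j}{x-\alpha_j}\Big(\frac{2\gamma}{x-\alpha_j}\Big)^\ell\le k2^{-\ell}W(x)+k\rho_02^{-q/2}\cdot\frac2\gamma\cdot4^\ell\le k\big(2^{-\ell}+12\cdot2^{-5\ell}\big)W(x)\le\frac{\delta W(x)}{1600}. \]
Therefore $\gamma W[1]>\delta W(x)/(12800q)$. Finally, by (ii),
\[ W(x)-W(x+\gamma)=\sum_j\frac{\gamma\,\omega_j}{(x-\alpha_j)(x+\gamma-\alpha_j)}\ge\frac{\gamma W[1]}3.\qedhere \]
\end{proof}

\begin{claim}\label{claim:success}
If $\lambda^*\le1$, then with probability at least $9/10$ Algorithm \ref{alg} returns a set $I$ in the support of the original distribution with $\lambda(I)<1+3\delta$.
\end{claim}

\begin{proof}
No element is decided twice, so there are at most $m+\delta/\gamma+2$ iterations. Choose $\varphi$ in Theorem \ref{thm:oracle} so that the failure probabilities of all calls add up to at most $1/100$. For the analysis, freeze the process as soon as it reaches line \ref{line:check} in an irregular state, or as soon as an estimate violates \eqref{eq:est} and before that estimate is used. Until then Claim \ref{claim:progress} applies to every iteration.

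There are at most $1+\log r\le k/10$ phases, and $x-\alpha_1\ge8\gamma$ at the beginning of each. We show that each of the three conditions for regularity fails with probability at most $1/100$.

\emph{Condition (ii).} Increasing $x$ decreases $V_{k,\gamma}$. So by Lemma \ref{lem:step}, $V_{k,\gamma}+2k\rho$ is a nonnegative supermartingale. Its initial value is at most $3km$, and it exceeds $2^k$ if (ii) fails. This has probability at most $3km2^{-k}<1/100$.

\emph{Condition (iii).} Condition on the history up to the beginning of a phase, and let $I_0$ be the value of $I$ at that time. The numbers $\beta_j$ of Fact \ref{fact:structure}(d) depend only on $I_0$, so they are fixed during the phase. They satisfy $x-\beta_j\ge8\gamma$ throughout it. Put
\[ \Psi=V_{q,8\gamma}-\sum_{j=1}^{r-\rho_0}\Big(\frac{8\gamma}{x-\beta_j}\Big)^q. \]
Pairing $\beta_j$ with $\alpha_{j+\rho_0}$ shows that $\Psi\le\rho_0$ at the beginning of the phase. Pairing $\beta_j$ with $\alpha_j$ writes $\Psi$, at any time in the phase, as a sum of $r$ nonnegative terms that are nonincreasing in $x$. The term of a root within $4\gamma$ of $x$ is at least $2^q-1$.

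By Lemma \ref{lem:step}, $\Psi+2q\rho$ is therefore a nonnegative supermartingale during the phase, with initial value at most $3q\rho_0$. So (iii) fails in this phase with probability at most $3q2^{q/2}/(2^q-1)\le120\ell\,2^{-10\ell}$. There are fewer than $2^\ell$ phases, so the total is below $1/100$.

\emph{Condition (i).} Let $U$ count the executions of line \ref{line:push}. By Lemma \ref{lem:step} and Claim \ref{claim:progress},
\[ \Big(1-\frac{\delta}{40000q}\Big)^{-U}W(x) \]
is a nonnegative supermartingale. It starts at a value at most $m/\delta$, so with probability at least $99/100$ it never exceeds $100m/\delta$. The frozen process has $x\le1+2\delta+9\gamma\le2$, and hence $W(x)\ge1/3$ at line \ref{line:check}. On this event, at every visit to that line,
\[ U\le\frac{40000q}\delta\ln\frac{300m}\delta\le\frac{40000q}{\delta}\cdot0.21k. \]
Consequently $x\le1+\delta+\gamma U+8\gamma k/10\le1+\delta+0.84\delta+0.16\delta$, which is (i).

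So with probability at least $96/100$ the process is never frozen, and it ends in a state with $|I|=r$ and $x\le1+2\delta$. The current distribution is then concentrated on $I$, and $P(z)=\chi_I((z+\delta)\one)$. Thus $\lambda(I)=\alpha_1+\delta<x+\delta\le1+3\delta$.
\end{proof}

It remains to remove the normalization and bound the running time. Let $\theta_0=\sum_ip_ih_{\{i\}}$, so that $\theta_0/r\le\lambda^*\le\theta_0$. If $\theta_0=0$, then $\lambda(S)=0$ on the whole support, and we find a set in the support by successive conditioning.

Otherwise, run Algorithm \ref{alg} on $h(\by/\theta)$ for each $\theta=\theta_0(1+\delta)^{-j}$ in $[\theta_0/r,\theta_0]$. A run with $\theta<\lambda^*$ might attempt an impossible operation or exceed its time bound, and is then abandoned. Accept the output $S$ of a run if $\mu(S)>0$ and $\lambda(S)<(1+3\delta)\theta$. The latter holds exactly when all $r+1$ Taylor coefficients of $\chi_S(z\one)$ at $(1+3\delta)\theta$ are positive. Return the accepted set with the smallest $\theta$. One of the values of $\theta$ lies in $[\lambda^*,(1+\delta)\lambda^*]$. So with probability at least $9/10$,
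\[ \lambda(S)\le(1+3\delta)(1+\delta)\lambda^*\le(1+\eps)\lambda^*. \]

By Theorem \ref{thm:oracle} and Claim \ref{claim:estimate}, the total time is $m^{O(1)}2^{O(K)}$, where
\[ K=O(\ell/\sqrt\gamma)=O(\delta^{-1}k^{1/2}\ell^{3/2})=O(k+\delta^{-2}\ell^3). \]
If $k\ge\delta^{-3}$, then $\delta^{-2}\ell^3=O(k^{2/3}\log^3k)=O(k)$. Otherwise $\ell=O(\log(1/\delta))$. In both cases $K=O(\log m+\delta^{-2}\log^3(1/\delta))$. This proves Theorem \ref{thm:main}, given Lemma \ref{lem:step} and Theorem \ref{thm:oracle}.

\subsection{Proof of Lemma \ref{lem:step}: Deciding One Element}\label{sec:step}

We will factor the common interlacer $B_i$ out of the polynomials before and after the decision. The remaining factors are compared by the following inequality.

\begin{lemma}\label{lem:series}
Let $f(u)=cu+\sum_\nu c_\nu u/(\tau_\nu-u)$ be a finite sum with $c,c_\nu\ge0$ and $\tau_\nu>0$. Let $N\ge1$ be an integer, let $t>0$, and let $E$ satisfy
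\begin{equation}\label{eq:E}
E\ge ct+\sum_\nu c_\nu\sum_{j=1}^N\min\{1,t/\tau_\nu\}^j.
\end{equation}
Put $\psi_f(a)=[u^N]\sum_{d\ge1}f^d/(d\,a^d)$. If $a>E$ and $0<\pi\le\min\{1,(a'-E)/(a-E)\}$, then
\[ \pi\,\psi_f(a')\le\psi_f(a)+t^{-N}\min\Big\{1-\pi,\ \frac{\pi E}{a'-E}\Big\}. \]
\end{lemma}

\begin{proof}
The function $\psi_f$ is nonnegative and nonincreasing, so we may assume that $E<a'<a$. Write $f=\sum_\nu\phi_\nu$, where $\phi_\nu=c_\nu\sum_{j\ge1}(u/\tau_\nu)^j$, and where $cu$ is one more summand, with $\tau_\nu=\infty$. For a word $\mathbf w=(\nu_1,\dots,\nu_d)$ put
\[ \wt(\mathbf w)=[u^N]\,\phi_{\nu_1}\cdots\phi_{\nu_d},\qquad\tau(\mathbf w)=\min_j\tau_{\nu_j}. \]
Call $\mathbf w$ \emph{near} if $\tau(\mathbf w)\le t$, and \emph{far} otherwise. Expanding the powers of $f$ splits $\psi_f$ into $\psi_{\rm near}+\psi_{\rm far}$.

Write $\psi_{\rm near}(a)=\sum_dn_da^{-d}$, so that $d\,n_d$ is the total weight of the near words of length $d$. This vanishes for $d>N$. The product $F$ belonging to a near word $\mathbf w$ is $1/(1-u/\tau(\mathbf w))$ times a series with nonnegative coefficients. Hence $[u^{N-j}]F\le\tau(\mathbf w)^j[u^N]F$. Appending a letter that does not lower the minimum, we get
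\[ \sum_{\nu:\,\tau_\nu\ge\tau(\mathbf w)}\wt(\mathbf w\nu)\le\wt(\mathbf w)\sum_{\nu:\,\tau_\nu\ge\tau(\mathbf w)}\sum_{j=1}^N\tau(\mathbf w)^j[u^j]\phi_\nu\le E\wt(\mathbf w), \]
where the last step uses $\tau(\mathbf w)\le\min\{t,\tau_\nu\}$. A near word of length $d+1$ has at least $d$ positions whose deletion leaves the minimum unchanged. Sum the weights over all pairs of a word and such a position. Since weights do not depend on the order of the letters, this gives $d\cdot(d+1)n_{d+1}\le(d+1)\cdot E\cdot d\,n_d$. So $n_{d+1}\le En_d$, and
\[ (a-E)\,\psi_{\rm near}(a)=n_1-\sum_{d\ge1}(En_d-n_{d+1})a^{-d} \]
is nondecreasing in $a$. It follows that $\pi\psi_{\rm near}(a')\le\psi_{\rm near}(a)$.

For the far words, truncate $\sum_{\tau_\nu>t}\phi_\nu$ at degree $N$. The value of the truncation at $t$ is at most $E$. So the far words of length $d$ have total weight at most $t^{-N}E^d$. This yields
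\[ \psi_{\rm far}(a')\le t^{-N}\frac E{a'-E} \]
and
\[ \psi_{\rm far}(a')-\psi_{\rm far}(a)\le t^{-N}\ln\frac{1-E/a}{1-E/a'}\le t^{-N}\ln\frac{a-E}{a'-E}\le t^{-N}\ln\frac1\pi. \]
Multiply both by $\pi$ and use $\pi\ln(1/\pi)\le1-\pi$. Since $\psi_{\rm far}(a)\ge0$, we obtain both required bounds on $\pi\psi_{\rm far}(a')-\psi_{\rm far}(a)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Drop the subscript $i$. Let $\sigma=1$ stand for inclusion and $\sigma=0$ for exclusion, with probabilities $\pi_1$ and $\pi_0$. Put
\[ A_1=x_i+\delta-D/B,\qquad A_0=O/B,\qquad A=P_\mu/B=A_0+A_1-\delta. \]
On the line $z\one+\delta\one_I$ we have $P=BA$ and $A=1/b$. The polynomial $P$ after outcome $\sigma$ is a positive multiple of $BA_\sigma$. The term $\delta$ in $A_1$ appears because adding $i$ to $I$ shifts the line in coordinate $i$. Define
\[ a=A(x)>0,\qquad a_\sigma=A_\sigma(x),\qquad f_\sigma(u)=a_\sigma-A_\sigma(x-u),\qquad f=f_0+f_1. \]
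By Facts \ref{fact:pick} and \ref{fact:structure}(b), each $f_\sigma$ has the form in Lemma \ref{lem:series}, where the $\tau_\nu$ are the distances from $x$ to roots of $B$. Put
\[ E_\sigma=8q\gamma\,[u]f_\sigma+k(2\gamma)^\ell[u^\ell]f_\sigma. \]
This number satisfies \eqref{eq:E} for $(N,t)=(q,8\gamma)$, because the inner sum there is at most $Nt/\tau_\nu$. It also satisfies \eqref{eq:E} for $(N,t)=(k,\gamma)$. Indeed, the inner sum is then at most $2\gamma/\tau_\nu$ if $\tau_\nu\ge2\gamma$, and at most $k(2\gamma/\tau_\nu)^\ell$ otherwise.

The series $b(x-u)=1/(a-f(u))$ dominates $f/a^2$ coefficient by coefficient, and $f_1(u)=u+\kappa(x-u)-\kappa(x)$. So the bound on the roughness gives
\[ E_0+E_1\le a^2R(b)\le\delta a/16,\qquad E_1=8q\gamma+R(\kappa)\le\delta/8. \]

We claim that
\begin{equation}\label{eq:slack}
\pi_\sigma\le\frac{a_\sigma-E_\sigma}{a-E_\sigma}\qquad\text{whenever }\pi_\sigma>0.
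\end{equation}
Let $y=x-\kappa(x)\le2$, so that $a_1=y+\delta$ and $a=a_0+y$. Condition \eqref{eq:pi} reads $y+\delta/4\le a\hat\pi\le a_1-\delta/4$. If $\pi_1>0$, then $\pi_1\le\hat\pi\le(a_1-\delta/4)/a$. This gives \eqref{eq:slack} for $\sigma=1$, and also $a_1>\delta/4\ge2E_1$. Next, $y/(a-E_0)\le(y+\delta/4)/a$. This is clear for $y\le0$, and follows from $E_0\le\delta a/16$ for $0<y\le2$. So if $\pi_0>0$, then
\[ \pi_0\le1-\hat\pi\le1-\frac y{a-E_0}=\frac{a_0-E_0}{a-E_0}. \]
This proves \eqref{eq:slack}.

In particular, an outcome of positive probability has $a_\sigma>0$. On $[x,\infty)$ the function $A_\sigma$ is nondecreasing and $B$ is positive. So $BA_\sigma$ is a nonzero polynomial with no root in $[x,\infty)$. Hence the conditioning is on an event of positive probability, and the result is a state.

Let $(N,t)$ be $(k,\gamma)$ or $(q,8\gamma)$. We have
\[ V_{N,t}=Nt^N[u^N]\big(-\ln P(x-u)\big)=Nt^N\Big([u^N]\big(-\ln B(x-u)\big)+\psi_f(a)\Big). \]
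The same formula holds after outcome $\sigma$, with $\psi_{f_\sigma}(a_\sigma)$ in place of $\psi_f(a)$. Apply Lemma \ref{lem:series} to each outcome of positive probability. In both cases the minimum in its conclusion is at most $\pi_1$: for $\sigma=0$ because $1-\pi_0=\pi_1$, and for $\sigma=1$ because $a_1\ge2E_1$. Also $f^d$ dominates $f_0^d+f_1^d$ coefficient by coefficient. Therefore
\[ \E\,\psi_{f_\sigma}(a_\sigma)\le\psi_{f_0}(a)+\psi_{f_1}(a)+2\pi_1t^{-N}\le\psi_f(a)+2\pi_1t^{-N}. \]
Thus $V_{N,t}$ increases by at most $2N\pi_1$ in expectation, while $\rho$ decreases by $\pi_1$ in expectation.

Finally, let $j\notin I+i$, and evaluate the multivariate functions at $x\one+\delta\one_I$. The new value of $b_j(x)$ is $\partial_jB/B+\partial_jA_\sigma/a_\sigma$, where an omitted element counts as zero. Fact \ref{fact:pick} gives $\partial_jA_\sigma\ge0$ for both values of $\sigma$. When $\pi_\sigma>0$, \eqref{eq:slack} and $\pi_\sigma\le1$ give $\pi_\sigma\le a_\sigma/a$. So the expected new value is at most
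\[ \frac{\partial_jB}B+\frac{\partial_jA_0+\partial_jA_1}a=b_j(x). \]
The term of $i$ leaves $W$ in both outcomes. Hence $W(x)$ does not increase in expectation.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:oracle} and \ref{thm:root}: Moments from a Markov Chain}

To the left of the roots, all terms of $P$ have the same sign. We estimate $b_i$ and $\kappa_i$ there by sampling, and then recover their moments by interpolation.

Fix $z\in[-40,-20]$ and let $\bx=z\one+\delta\one_I$, so that every $x_j\le-19$. Put $c_T=\Pr_\mu[T\subseteq S]\,h_T$, and let $\zeta$ be the distribution on subsets of $[m]$ with
\[ \zeta(T)\propto c_T\prod_{j\in T}|x_j|^{-1}. \]

\begin{lemma}\label{lem:sample}
If $\alpha_1\le2$, one can sample from $\zeta$ within total variation distance $\eta'\le 1/2$ in time $m^{O(1)}\log(1/\eta')$.
\end{lemma}

\begin{proof}
Apply Fact \ref{fact:submod} to $h$ and to $g_\mu(\one+\by)$. It shows that the support of $\zeta$ is closed under subsets, and that the ratio $c_{T+j}/c_T$ is nonincreasing in $T$ on the support. For $T$ in the support let $y_j(T)=\zeta(T+j)/\zeta(T)$ if $j\notin T$, and $y_j(T)=0$ if $j\in T$. We claim that if $i\notin T$ and $T+i$ is in the support, then
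\begin{equation}\label{eq:influence}
\sum_{j=1}^m\big(y_j(T)-y_j(T+i)\big)\le\frac12.
\end{equation}
All the terms are nonnegative. So the left side is at most $(s(T)-s(T+i))/19$, where $s(T)=\sum_{j\notin T}c_{T+j}/c_T$. The number $s(T)$ is the sum of the roots of
\[ Q_T(w)=\sum_{U\cap T=\emptyset}(-1)^{|U|}\frac{c_{T\cup U}}{c_T}\,w^{r-|T|-|U|}. \]
This is the polynomial $P$, with no included elements, of the instance formed by the law of $S\setminus T$ given $T\subseteq S$ and the admissible polynomial $\partial^Th/h_T$. In that instance $D_i$ is a positive multiple of $Q_{T+i}$.

By Fact \ref{fact:structure}(b), $B_i$ interlaces $Q_T$, and $D_i/B_i$ is a Stieltjes function that is positive at infinity. Number all roots in decreasing order. The $j$th root of $D_i$ is then at most the $j$th root of $B_i$, and at least the $(j+1)$st when that exists. So the $j$th root of $Q_{T+i}$ is at most the $j$th root of $Q_T$, and at least the $(j+2)$nd when that exists. By induction and Fact \ref{fact:structure}(a), the roots of every $Q_T$ lie in $[0,\lambda^*]\subseteq[0,3]$. It follows that $s(T)-s(T+i)\le6$, which proves \eqref{eq:influence}. The term $j=i$ shows in particular that $y_i(T)\le1/2$.

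Consider the following chain. Pick $j\in[m]$ uniformly. If $j\in T$, remove it. Otherwise add it with probability $y_j(T)$. The chain is reversible with respect to $\zeta$. Couple copies at $T$ and $T+i$ by using the same $j$ and the same uniform random number. If $j=i$, they meet with probability $1-y_i(T)$, and otherwise stay at Hamming distance one. If $j\ne i$, their distance grows by one with probability $y_j(T)-y_j(T+i)$, and is otherwise unchanged. By \eqref{eq:influence}, the expected distance after one step is at most $1-1/(2m)$.

On a family closed under subsets, Hamming distance is the path metric generated by such pairs. By path coupling \cite{BD}, the chain started at $\emptyset$ is within total variation distance $m(1-1/(2m))^t$ of $\zeta$ after $t$ steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oracle}]
The monomial $\bx^S=(z+\delta)^{|I|}z^\rho$ is the same for all $S$ in the support of $\mu$. Hence
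\[ P(z)=(z+\delta)^{|I|}z^\rho\sum_S\sum_{T\subseteq S}\mu(S)\,h_T\prod_{j\in T}|x_j|^{-1}. \]
The terms with $i\in S\setminus T$ add up to $zB_i$, and those with $i\in T$ add up to $-D_i$. Therefore
\[ z\,b_i(z)=\E_{T\sim\zeta}\Big[\mathbf 1_{\{i\notin T\}}\Pr_\mu[i\in S\mid T\subseteq S]\Big],\qquad -b_i(z)\kappa_i(z)=\Pr_{T\sim\zeta}[i\in T]. \]
Both are expectations of computable functions with values in $[0,1]$. The first is at least $p_i/2$, since $b_i$ has mass $p_i$ and poles in $[-1,2]$. By Lemma \ref{lem:sample} and Hoeffding's inequality, we can estimate $b_i(z)$ with additive error $\eta'$ in time $(m/\eta')^{O(1)}$, and $\kappa_i(z)$ in time $(m/(\eta'p_i))^{O(1)}$.

Let $g$ be $b_i$ or $\kappa_i$. We need an upper bound $M\ge1$ on its mass. For $b_i$ take $M=1$. For $\kappa_i$, Fact \ref{fact:structure} gives $b_i(3)\ge p_i/4$ and $b_i(3)\kappa_i(3)\le2m$. The mass is at most $4\kappa_i(3)$, so we can take $M=32m/p_i$.

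Take the nodes $z_j=-20-20j/L$ for $0\le j\le L$, and put $\Omega(z)=\prod_j(z-z_j)$. Let $\tilde g(z)$ be $z^{-L}$ times the polynomial of degree at most $L$ that agrees with $z^Lg(z)$ at the nodes. Then
\[ g(z)-\tilde g(z)=\sum_\nu\frac{w_\nu}{z-s_\nu}\Big(\frac{s_\nu}z\Big)^L\frac{\Omega(z)}{\Omega(s_\nu)}. \]
Indeed, constants are reproduced exactly, and for $g=1/(z-s)$ the interpolating polynomial is $(z^L-s^L\Omega(z)/\Omega(s))/(z-s)$.

On the circle $|z|=20$ we have $|s_\nu/z|\le1/10$ and $|z-z_j|/|s_\nu-z_j|\le40/19$. So $|g-\tilde g|\le M4^{-L}$ there. On the same circle, the $j$th Lagrange basis polynomial is at most $(3L)^L/(j!(L-j)!)\le(3e)^L\binom Lj$ in absolute value, and $|z_j/z|\le2$. So errors of size $\eta'$ at the nodes change $\tilde g$ by at most $33^L\eta'$.

The function $\tilde g$ is a polynomial in $1/z$. By Cauchy's estimate, its computed coefficient of $z^{-d}$ differs from $M_d$ by at most $20^d(M4^{-L}+33^L\eta')$. This is at most $\eta$ for all $d\le K$, for suitable $L=O(K+\log(M/\eta))$ and $\eta'=2^{-O(L)}$. Taking medians of independent repetitions reduces the failure probability.
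\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:root}]
We run the test of \cite{AOSS} on approximate power sums. Put $\eps'=\eps/3$ and $I=\emptyset$, and suppose first that $\lambda^*\le2$. The moments of $W=P'/P$ are the power sums of the roots. By Theorem \ref{thm:oracle} we can therefore estimate $Z=\sum_jT_K(\alpha_j)$ with error at most $1$ in time $m^{O(1)}2^{O(K)}$.

If $\lambda^*\le1$, then $Z\le r$. If $\lambda^*\ge1+\eps'$, then $Z\ge\frac12(1+\sqrt{2\eps'})^K-r\ge r+3$ for some $K=O(\log m/\sqrt\eps)$. So an estimate above $r+1$ implies $\lambda^*>1$, and any other estimate implies $\lambda^*<1+\eps'$.

If $\theta_0=\sum_ip_ih_{\{i\}}$ is zero, then $\lambda^*=0$. Otherwise apply the test to $h(\by/\theta)$, starting with $\theta=\theta_0$ and dividing $\theta$ by $1+\eps'$ until the estimate exceeds $r+1$. At every test $\lambda^*\le(1+\eps')^2\theta\le2\theta$, so the test is valid. After $O(\log m/\eps)$ tests we stop with $\theta<\lambda^*\le(1+\eps)\theta$.
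\end{proof}

\section{Applications to Interlacing Families}\label{sec:apps}

To apply Theorem \ref{thm:main}, we only need to evaluate $g_\mu$ and $h$ and to quote a bound on $\lambda^*$. In this section $\eps>0$ is fixed and all algorithms are randomized.

\subsection{Kadison--Singer}

Let $X_1,\dots,X_r$ be independent random vectors with finite, explicitly listed supports. Take one element for each possible value of each $X_j$. Then $g_\mu$ is a product of linear forms with nonnegative coefficients, so it is stable and easy to evaluate.

\begin{corollary}\label{cor:KS}
In polynomial time one can find an outcome of $X_1,\dots,X_r$ for which $\norm{\sum_jX_jX_j^*}$ is at most $1+\eps$ times the largest root of $\E\det(zI-\sum_jX_jX_j^*)$.
\end{corollary}

Suppose that $\sum_j\E X_jX_j^*=I$ and $\E\norm{X_j}^2\le\beta$ for all $j$. Then this root is at most $(1+\sqrt\beta)^2$ \cite[Theorems 4.1 and 5.1]{MSS2}. If each $X_j$ takes two values and $\beta<1/2$, it is at most $1+2\sqrt{\beta(1-\beta)}$ \cite[Theorem 1.5]{BCMS}.

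Now let $\sum_ju_ju_j^*=I$ with $\norm{u_j}^2\le\alpha$. As in \cite{MSS2}, let $X_j$ be $\sqrt s\,u_j$ placed in one of $s$ orthogonal copies of the space, chosen uniformly. Corollary \ref{cor:KS} finds a partition of the vectors into $s$ parts, each of whose sums has norm at most
\[ (1+\eps)\big(1/\sqrt s+\sqrt\alpha\big)^2. \]
For $s=2$ and $\alpha<1/4$, the same algorithm achieves $(1+\eps)\big(\frac12+\sqrt{2\alpha(1-2\alpha)}\big)$.

\subsection{Strongly Rayleigh Distributions}

Let $\mu$ be a strongly Rayleigh distribution on sets of a fixed size, with all marginals at most $\eps_1$. Let $v_1,\dots,v_m\in\R^n$ satisfy $\sum_iv_iv_i^T=I$ and $\norm{v_i}^2\le\eps_2$. Put $\beta=\eps_1+\eps_2$. In their work on the asymmetric traveling salesman problem, Anari and Oveis Gharan proved that $\lambda^*\le4\beta+2\beta^2$; see \cite[Theorem 4.1]{AO} and the deduction of their main theorem from it.

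\begin{corollary}
Given an oracle for $g_\mu$, one can find in polynomial time a set $S$ in the support of $\mu$ with $\norm{\sum_{i\in S}v_iv_i^T}\le(1+\eps)(4\beta+2\beta^2)$.
\end{corollary}

The running time does not depend on $\beta$, so this makes their theorem constructive throughout its range. For random spanning trees, the oracle is provided by the matrix-tree theorem.

\subsection{Lifts of Graphs}

Let $G$ have maximum degree $\Delta$, and let $A_s$ be its adjacency matrix with edge signs $s$. Then
\[ \Delta I+A_s=\sum_{\{u,v\}\in E(G)}(e_u+s_{uv}e_v)(e_u+s_{uv}e_v)^T+\sum_u(\Delta-\deg u)\,e_ue_u^T. \]
For uniform signs, $\E\det(zI-A_s)$ is the matching polynomial of $G$ \cite{GG}. Its largest root $\vartheta(G)$ is at most the spectral radius of the universal cover of $G$ \cite{MSS1}, and hence at most $\Delta$. Corollary \ref{cor:KS} with accuracy $\eps/(2\Delta)$ gives the following statement, which does not require $G$ to be regular.

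\begin{corollary}
For graphs of bounded degree, one can find in polynomial time a signing with $\lambda_{\max}(A_s)\le\vartheta(G)+\eps$.
\end{corollary}

\subsection{Hyperbolic Polynomials}

Let $H$ be hyperbolic with respect to $e$, and let $v_1,\dots,v_m$ be vectors of rank at most one in its closed hyperbolicity cone; see Br\"and\'en \cite{Bra} for these notions. Then $h(\by)=H(e+\sum_iy_iv_i)/H(e)$ is admissible, and $\chi_S(z\one)$ equals $H(ze-\sum_{i\in S}v_i)/H(e)$ up to a power of $z$. So $\lambda(S)$ is the largest hyperbolic eigenvalue of $\sum_{i\in S}v_i$. Given oracles for $H$ and $g_\mu$, Theorem \ref{thm:main} finds in polynomial time a set for which this eigenvalue is at most $1+\eps$ times the largest root of $\E H(ze-\sum_{i\in S}v_i)$.

\appendix
\section{Proofs of Preliminary Facts}\label{app}

\begin{proof}[Proof of Fact \ref{fact:pick}]
The polynomial $B$ is a derivative of a stable polynomial, so it is stable. If all $x_j$ lie in the upper half-plane, then $\mathrm{Im}(A/B)\ge0$, since otherwise $w=-A/B$ would give a zero. By continuity, this persists when the $x_j$ lie in the closed upper half-plane and $B\ne0$. Giving a single coordinate of a real point a small positive imaginary part shows that $\partial_j(A/B)\ge0$.

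On the line $\by+z\one$, the ratio is a real rational function with nonnegative imaginary part on the upper half-plane. Its behavior near a pole forces that pole to be real and simple, with negative residue. Its behavior at infinity forces the polynomial part to be $c_0+cz$ with $c\ge0$.
\end{proof}

\begin{proof}[Proof of Fact \ref{fact:submod}]
Let $F=A+y_iB$ be multiaffine and stable. For $j\ne i$, Fact \ref{fact:pick} and continuity give $\partial_iF\,\partial_jF-F\,\partial_i\partial_jF=B\,\partial_jA-A\,\partial_jB\ge0$ at all real points. Taking $F=\partial^Th$ at the origin gives the inequality; it is trivial if $\partial^Th=0$.

Taking $F=h$ shows that $\partial_ih/h$ is nonincreasing in every variable on the nonnegative orthant, where it is also nonnegative. So $h_{\{i\}}=0$ implies $\partial_ih=0$. Consequently, if $h_U>0$ and $i\in U$, then $h_{\{i\}}>0$ and $\partial_ih/h_{\{i\}}$ is admissible. Repeating this along the elements of any $T\subseteq U$ shows that $h_T>0$.
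\end{proof}

\begin{proof}[Proof of Fact \ref{fact:structure}]
We begin with an observation. If $F=A+x_iB$ is stable with $B\ne0$, then $F/B=x_i+A/B$ has positive imaginary part when all variables do. So for multiaffine stable $F$ and any sum $\mathcal D$ of the operators $\partial_i$, we have $\mathrm{Im}(\mathcal DF/F)\le0$ there. Suppose that on our line the degree of $\mathcal DF$ is one less than that of $F$. As in the proof of Fact \ref{fact:pick}, $\mathcal DF/F$ is then a Stieltjes function that vanishes at infinity. Hence $\mathcal DF$ interlaces $F$ on the line.

(a) The polynomial $P$ is monic, and it is real-rooted by stability. For $z<-\delta$, all nonzero terms of all $\chi_S$ have sign $(-1)^r$, so $P(z)\ne0$. Each $\partial^TP_\mu$ either vanishes identically or has leading term $\Pr[T\subseteq S]z^{r-|T|}$ on the line. In the second case, repeated interlacing shows that it is positive for $z>\alpha_1$. So for $z>\alpha_1$, the Taylor coefficients of $P_\mu$ at $z\one+\delta\one_I$ are nonnegative and the constant term is positive. Thus $P_\mu((z+\delta)\one)>0$, which gives $\lambda^*\le\alpha_1+\delta$.

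(b) The distribution $\mu$ conditioned on $i\in S$ is strongly Rayleigh, so $x_iB_i-D_i$ is stable. Multiplying the weights of the sets containing $i$ by $t>0$ also preserves this property, so $O_i+t(x_iB_i-D_i)$ is stable. Substituting $x_i=w/t$ and letting $t\to0$ shows that $O_i+wB_i$ is stable.

On the line, $B_i$ has leading term $p_iz^{r-1}$. The observation gives the interlacing and the assertions about $b_i$. The polynomial $D_i$ has degree at most $r-1$, and its coefficient of $z^{r-1}$ is $p_ih_{\{i\}}$. Fact \ref{fact:pick}, applied to $-D_i+wB_i$, gives the assertions about $\kappa_i$.

(c) By the observation, $W$ and $\sum_{i\in I}\partial_iP_\mu/P_\mu$ both have nonnegative residues. Their sum is $P'/P=\sum_j1/(z-\alpha_j)$. So we can take $\omega_j\in[0,1]$, and $\sum_j\omega_j=\sum_{i\notin I}p_i=\rho$. Every set in the support has exactly $\rho$ elements outside $I$, so $\sum_{i\notin I}(zB_i-D_i)=\rho P$. Dividing by $P$ gives $\sum_{i\notin I}b_i\kappa_i=zW-\rho$, which is the second formula.

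(d) Let $\mathcal D=\sum_{i\notin I_0}\partial_i$. For $j\le\rho_0$, the stable polynomial $\mathcal D^jP_\mu$ has degree $r-j$ on the line, with leading coefficient $\rho_0!/(\rho_0-j)!$. So each of these polynomials interlaces the previous one. The part of $\chi_S$ of degree $\rho_0$ in the variables outside $I_0$ is $\bx^{S\setminus I_0}\chi_{I_0}$. Hence $\mathcal D^{\rho_0}P_\mu=\rho_0!\,\chi_{I_0}$, which on the line equals $\rho_0!\,\chi_{I_0}((z+\delta)\one)$. The $\rho_0$ interlacings give the stated inequalities.
\end{proof}

\end{document}
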